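\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25truemm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\Res}[1]{(\mathrm{Res}_{#1})}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
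\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}
\title{Twisted arcs and a local\\ Grothendieck--Ogg--Shafarevich formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We express the Euler characteristic of a constructible \'etale sheaf on a proper variety of positive characteristic as the Euler integral of a constructible function whose value at a point depends only on the henselian germ. No condition is imposed on the rank or on the ramification. The function is built from arcs twisted by one Artin--Schreier extension, by means of a fixed point formula for automorphisms of order $p$. In dimension $n$ we assume resolution of singularities in dimension $n+1$; the results are unconditional for $n\le 2$.
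\end{abstract}

\section*{Introduction}

The index of a holonomic $\mathcal{D}$-module on a compact complex manifold is the Euler integral of its local index, and the contribution of irregular singularities is carried by Mebkhout's irregularity sheaf \cite{Me}. For \'etale sheaves on a curve of characteristic $p>0$, the Grothendieck--Ogg--Shafarevich formula has the same shape, with the Swan conductor as the local term. Deligne and Laumon \cite{La} extended it to surfaces in the absence of fierce ramification.

The later generalizations are intersection-theoretic. They use Kato's cycle of a clean rank one sheaf \cite{Ka}, the Swan class of Kato and Saito \cite{KS}, or Saito's characteristic cycle \cite{Sa}. They involve numbers, such as the self-intersection of a boundary divisor, which cannot be read from germs at closed points. Moreover, computing them from ramification requires a model on which the ramification is non-degenerate. For instance, Yatagawa's computation \cite{Ya} of the characteristic cycle of a rank one sheaf on a surface rests on Kato's theorem that the sheaf becomes clean after blow-ups. As far as we know, the existence of clean models in higher dimension has not been deduced from resolution of singularities, even in rank one.

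In this paper we show that the formula for curves keeps its local shape in every dimension, and we give the local terms without using clean models. Let $k$ be an algebraically closed field of characteristic $p>0$ and $\Lambda$ a finite field of characteristic $\ell\neq p$. A variety is a separated scheme of finite type. We use resolution of singularities in its usual form:

\begin{itemize}
\item[$\Res{n}$] For every integral $k$-variety $T$ of dimension $\le n$ and every smooth dense open $W\subset T$, there is a proper birational morphism $\overline{W}\to T$ which is an isomorphism over $W$, such that $\overline{W}$ is smooth and $\overline{W}-W$ is a divisor with simple normal crossings.
\end{itemize}

\begin{thm}[Theorem \ref{main}]\label{intro1}
Assume $\Res{n+1}$. To every constructible sheaf $\cF$ of $\Lambda$-modules on a variety $X$ of dimension $\le n$ is attached a constructible function $\Sw(\cF)\colon X(k)\to\Q$, additive in $\cF$. Its value at $x$ depends only on the henselization of $(X,\cF)$ at $x$, and is the Swan conductor if $X$ is a smooth curve. If $X$ is proper, then
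\[
\chi(X,\cF)=\int_{X}\bigl(\rk\cF-\Sw(\cF)\bigr)\,d\chi .
\]
\end{thm}

\noindent
Consequently the Euler characteristic is unchanged when a proper variety with a sheaf is cut into pieces and reassembled with the same germs (Corollary \ref{cutpaste}). For a fixed variety this is a theorem of Deligne \cite{Il}. We also obtain a formula for the intersection numbers which determine the characteristic cycle, in any rank (Corollary \ref{cc}).

The source of the local terms is the following fixed point formula. For an integer $m>0$ prime to $p$, let $\rho_{m}$ be the automorphism $s\mapsto s(1+s^{m})^{-1/m}$ of $k[[s]]$, which has order $p$.

\begin{thm}[Corollary \ref{proj}]\label{intro2}
Let $\sigma$ be an automorphism of order $p$ of a smooth projective variety $Y$ of dimension $d$, and assume $\Res{d+1}$. For every sufficiently divisible $m$ prime to $p$ and every $\nu\gg m$, we have
\[
\Tr\bigl(\sigma,H^{*}(Y,\Q_{\ell})\bigr)
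=\chi_{c}\bigl(\{\gamma\colon\Spec k[s]/(s^{p\nu})\to Y\mid \sigma\circ\gamma=\gamma\circ\rho_{m}\}\bigr).
\]
\end{thm}

\noindent
No assumption is made on the fixed scheme of $\sigma$. The version for open varieties computes the Euler characteristic of an arbitrary Artin--Schreier sheaf (Corollary \ref{as}).

The hypothesis $\Res{3}$ is a theorem \cite{CP}, \cite{CJS}. Thus everything below is unconditional for curves and surfaces, and it is conditional in higher dimension. Perry and Schreieder \cite{PS} sketch a proof of resolution when $p$ is large compared with the dimension, and report the release of a formal proof in all characteristics. We have not checked that these give the precise form $\Res{n}$, and we do not use them. We do not need equivariant or functorial resolution.

We outline the proof. Dividing $Y\times\A^{1}$ by the diagonal action of $\Z/p\Z$ gives a smooth variety with a function $h=w^{p}-w$. On a normal crossings model, the divisor of $h$ has degree zero against a logarithmic Chern class. This is a linear relation among the Euler characteristics of the contact loci of $h$. Each contact locus, except those with a pole of order prime to $p$, can be translated onto a set of arcs stable under the rotation $t\mapsto ct$. Its Euler characteristic is then that of the constant arcs. The relation determines the remaining contact loci, and this is the fixed point formula. Applied to cyclic powers of a finite \'etale covering, it gives a Riemann--Hurwitz formula which is additive in the covering. A canonical lifting of representations to the Burnside ring turns this into an operator $\Irr$ on the Grothendieck group of sheaves. The operator lowers the dimension of supports, and iterating it gives the function $\Sw$.

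The class that we attach to a set of arcs is the motivic Serre invariant of Loeser and Sebag \cite{LS}, extended to open varieties as in Nicaise \cite{Ni}. The computation of contact loci on a normal crossings model is that of Denef and Loeser \cite{DeLo}. Their formula and the trace formula of Nicaise and Sebag \cite{NS} concern tame monodromy. Arcs twisted by Artin--Schreier extensions appear in Yasuda's wild McKay correspondence \cite{Yas}, where one integrates over all such extensions; here we fix one. The use of cyclic powers for Adams operations is classical, and the lifting to the Burnside ring is modelled on Boltje's canonical induction \cite{Bo}.

In Section \ref{s1} we collect what we need about classes of sets of arcs. We prove the fixed point formula in Section \ref{s2} and the Riemann--Hurwitz formula in Section \ref{s3}. The main theorem and its corollaries are stated in Subsection \ref{s41}, and the theorem is proved in Subsection \ref{s42}.

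\section{Classes of sets of arcs}\label{s1}

\subsection{Grothendieck groups}

For a $k$-variety $X$, let $K_{0}(X)$ be the Grothendieck group of constructible sheaves of $\Lambda$-modules, tensored with $\Q$. The compactly supported Euler characteristic identifies $K_{0}(\Spec k)$ with $\Q$. For $\alpha\in K_{0}(X)$, the ranks of the stalks form a constructible function $\rk\alpha$. For a constructible function $e$, we put $\int_{X}e\,d\chi=\sum_{a}a\cdot\chi_{c}(e^{-1}(a))$.

For a variety $a\colon T\to X$, we put $[T]=[Ra_{!}\Lambda]\in K_{0}(X)$. This class is additive, so it is defined for constructible subsets of $T$. It is preserved by $X$-morphisms which are bijective on $k$-points.

For an automorphism $g$ of finite order of a variety $T$, we put $L(g,T)=\Tr(g,H^{*}_{c}(T,\Q_{\ell}))$. We use the following facts \cite[\S 3]{DL}. The number $L(g,T)$ is an integer, and hence depends only on the group generated by $g$. If a finite group acts freely on $T$, then $L(g,T)=0$ unless the order of $g$ is a power of $p$. For a non-zero integer $N$, we write $N'$ for the prime-to-$p$ part of $|N|$.

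\begin{lem}\label{basic}
Let $q\colon T'\to T$ be a morphism of varieties over $X$ and $A\subset T$ a constructible subset.
\begin{enumerate}
\item If the reduced fiber of $q$ at every $k$-point of $A$ is an affine space, then $[q^{-1}A]=[A]$.
\item If $q$ is a $\Gm$-torsor, then $[T']=0$.
\item If $q$ is a $\mu_{N}$-torsor, then $\chi_{c}(T')=N'\chi_{c}(T)$.
\item If $\Gm$ acts on $T$ and stabilizes $A$, then $\chi_{c}(A)=\chi_{c}(A\cap T^{\Gm})$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), the complex $Rq_{!}\Lambda$ is of the form $\Lambda(-e)[-2e]$ on each member of a stratification of $A$. In (ii), its cohomology sheaves are $\Lambda$ and $\Lambda(-1)$, in degrees $1$ and $2$. Tate twists are trivial over $k$, so (i) and (ii) follow. The assertion (iii) follows from the facts above, since a $\mu_{p^{j}}$-torsor is a universal homeomorphism. For (iv), stratify the complement of the fixed locus by torsors under quotients $\Gm/\mu_{N}$ and apply (ii).
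\end{proof}

\subsection{Measurable sets}

We put $\cO=k[[t]]$ and $K=k((t))$. An $\cO$-variety or $K$-variety \emph{over $X$} is one equipped with a $k$-morphism to $X$. For an $\cO$-variety $\cV$ over $X$, let $J_{n}(\cV)$ be the $k$-variety of $\cO/t^{n+1}$-points of $\cV$. It is a variety over $X$ through the special fiber. Let $\pi_{n}\colon\cV(\cO)\to J_{n}(\cV)(k)$ be the truncation. A \emph{cylinder} is the inverse image by some $\pi_{n}$ of a constructible set. If $\cV$ is smooth and $A$ is a cylinder, then $[\pi_{n}A]$ is independent of $n\gg 0$ by Lemma \ref{basic} (i).

We use two standard results on an $\cO$-variety $\cV$ with smooth generic fiber.
\begin{itemize}
\item (N\'eron \cite[3.1, Theorem 3]{BLR}.) There is a \emph{smoothening}: a morphism $\cV'\to\cV$ from a smooth $\cO$-variety which is an isomorphism on generic fibers and a bijection on $\cO$-points.
\item (Elkik \cite[Lemme 1]{El}.) There is an integer $c$ such that, for $n\gg 0$, every point of $J_{n}(\cV)(k)$ is congruent modulo $t^{n+1-c}$ to a point of $\cV(\cO)$.
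\end{itemize}

\begin{lem}\label{change}
Let $g\colon\cV'\to\cV$ be a morphism of $\cO$-varieties over $X$. Assume that $\cV'$ is smooth and that $g_{K}$ is an open immersion. If $A\subset\cV'(\cO)$ is a cylinder, then $g(A)$ is a cylinder and $[\pi_{n}g(A)]=[\pi_{n}A]$ for $n\gg 0$.
\end{lem}

\begin{proof}
We first show that there is an integer $c$ with the following property. If $n\gg0$, $\gamma\in\cV'(\cO)$, and $\delta\in\cV(\cO)$ is congruent to $g(\gamma)$ modulo $t^{n+1}$, then $\delta=g(\delta')$ for some $\delta'$ congruent to $\gamma$ modulo $t^{n+1-c}$.

We may assume $\cV'=\Spec B'$ and $\cV=\Spec B$. Cover $\cV'_{K}$ by finitely many principal open subsets $D(f_{i})$ of $\cV_{K}$, with $f_{i}\in B$. For some $e$, the element $t^{e}$ lies in the ideal of $B'$ generated by the $f_{i}$, and, for every $i$, each of finitely many generators of $B'$ has the form $b/(tf_{i})^{e}$ with $b\in B$. Some $f_{i}$ has order $\le e$ at $\gamma$, and it has the same order at $\delta$. Evaluating the generators at $\delta$ gives the property with $c=e(e+1)$.

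The map $g$ is injective on $\cO$-points. Hence, for $n\gg0$, the fiber of $J_{n}(g)$ through $\pi_{n}\gamma$ consists of jets congruent to $\gamma$ modulo $t^{n+1-c}$. If $n+1\ge 2c$, such jets form the vector space
$\Hom_{\cO}(\gamma^{*}\Omega^{1}_{\cV'/\cO},t^{n+1-c}\cO/t^{n+1}\cO)$,
and the fiber is the kernel of the linear map induced by $dg$. Thus the non-empty reduced fibers of $J_{n}(g)$ are affine spaces, the set $\pi_{n}A$ is a union of fibers, and $g(A)$ is a cylinder. We conclude by Lemma \ref{basic} (i).
\end{proof}

\begin{defn}
Let $V$ be a smooth $K$-variety over $X$. A subset $A\subset V(K)$ is \emph{measurable} if it is a cylinder in $\cV(\cO)$ for some smooth $\cO$-variety $\cV$ over $X$ with generic fiber $V$. We then put $\cl{A}=[\pi_{n}A]\in K_{0}(X)$ for $n\gg0$.
\end{defn}

The class does not depend on $\cV$. Indeed, given two choices, we apply Lemma \ref{change} to a smoothening of the closure of the diagonal in their product. The same argument shows that $\cl{A}$ is unchanged if $V$ is replaced by an open subscheme in which $A$ is measurable. In particular $\cl{A}$ is invariant under $K$-automorphisms of $V$ over $X$.

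\begin{lem}\label{anymodel}
Let $\cV$ be an $\cO$-variety over $X$ and $\cJ$ a coherent ideal on $\cV$ such that $V=\cV_{K}-V(\cJ)$ is smooth. Let $A\subset\cV(\cO)$ be a cylinder on which $\ord\cJ$ is bounded. Then $A$ is measurable in $V(K)$, and $\cl{A}=[\pi_{n}A]$ for $n\gg0$.
\end{lem}

\begin{proof}
Suppose $\ord\cJ\le r$ on $A$. Blow up $\cJ+(t^{r})$ and take the open subscheme where $\cJ$ generates the pull-back of this ideal. Its generic fiber is $V$, and every point of $A$ lifts to it. Apply Lemma \ref{change} to a smoothening of this scheme.
\end{proof}

\begin{lem}\label{tube}
\begin{enumerate}
\item Let $\cZ$ be an $\cO$-variety over $X$ with smooth generic fiber. Let $C\subset J_{n_{0}}(\cZ)$ be constructible, and let $C_{n}\subset J_{n}(\cZ)$ and $C_{\infty}\subset\cZ(\cO)$ be its inverse images. Then $[C_{n}]=\cl{C_{\infty}}$ for $n\gg0$.
\item Let $\cV$ be a smooth $\cO$-variety over $X$ and $A\subset\cV(\cO)$ a cylinder. Let $\cJ$ be an ideal defining a closed subscheme with smooth generic fiber $Z$. Then $\cl{A\cap\{\ord\cJ>n\}}=\cl{A\cap Z(K)}$ for $n\gg0$.
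\end{enumerate}
\end{lem}

\begin{proof}
(i) Put $n_{1}=\lceil n/2\rceil$. By Elkik's theorem, the image of $C_{n}$ in $J_{n_{1}}(\cZ)$ is $\pi_{n_{1}}C_{\infty}$ for $n\gg 0$. The non-empty fibers of $J_{n}(\cZ)\to J_{n_{1}}(\cZ)$ are affine spaces, since the ideal $t^{n_{1}+1}\cO/t^{n+1}\cO$ has square zero. Apply Lemma \ref{basic} (i) and Lemma \ref{anymodel}.

(ii) If $\cZ=V(\cJ)$, then $\pi_{n}(A\cap\{\ord\cJ>n\})=\pi_{n}A\cap J_{n}(\cZ)$ for $n\gg0$. Apply (i).
\end{proof}

\section{Twisted arcs and the fixed point formula}\label{s2}

\subsection{Twisted arcs}

Let $Y$ be a smooth variety over $X$ of dimension $\le d$. Let $\sigma$ be an $X$-automorphism of $Y$ with $\sigma^{p}=1$, and assume that $Y$ is covered by $\sigma$-stable affine open subschemes. We let $\Z/p\Z$ act on $Y$ by $\sigma$ and on $\A^{1}=\Spec k[w]$ by $w\mapsto w+1$. We put
\[
Q=Y/(\Z/p\Z),\qquad W=(Y\times\A^{1})/(\Z/p\Z),\qquad h=w^{p}-w\colon W\to\A^{1}.
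\]
The morphism $h$ is smooth, its fiber at $0$ is $Y$, and $W\to Q\times\A^{1}$ is finite.

For $m>0$ prime to $p$, let $Y_{m}$ be the fiber of $h$ at the point $t^{-m}\in\A^{1}(K)$. It is the twist of $Y$ by the cyclic extension $L_{m}=K[w]/(w^{p}-w-t^{-m})$. Its $K$-points are the equivariant morphisms $\Spec L_{m}\to Y$, which we call \emph{twisted arcs}.

A \emph{boundary datum} consists of an open immersion of $Q$ into a variety $\overline{Q}$ proper over $X$, and of coherent ideals $I_{1},\dots,I_{s}$ on $\overline{Q}$ whose zero loci have union $\overline{Q}-Q$. For $r\in\Z_{\ge0}^{s}$, let $B_{r}\subset W(K)$ be the set of points whose image in $Q(K)$ extends to an $\cO$-point of $\overline{Q}$ with $\ord I_{j}\le r_{j}$ for all $j$. We write $r\gg 0$ when all the $r_{j}$ are large. For an integer $M\neq0$, we put
\[
C_{M,r}=\{\gamma\in B_{r}\mid h(\gamma)\in t^{M}(1+t\cO)\},\qquad
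D_{M,r}=\{\gamma\in B_{r}\mid \ord h(\gamma)>M\}.
\]
Let $T$ be the normalization of $\overline{Q}\times\PP^{1}$ in $W$. By Lemma \ref{anymodel} applied to $T_{\cO}$, these sets are measurable in $W(K)$. By the same lemma applied to $T\times_{\PP^{1}}\Spec\cO$, the set $Y_{m}(K)\cap B_{r}$ is measurable in $Y_{m}(K)$. We put
\[
S_{m,r}(Y,\sigma)=\cl{Y_{m}(K)\cap B_{r}}\in K_{0}(X).
\]

In the rest of this section we assume $\Res{d+1}$. Replacing $\overline{Q}$ by the closure of $Q$ and blowing up the $I_{j}$ does not change $B_{r}$, so we may assume that the $I_{j}$ are invertible. Applying $\Res{d+1}$ to the components of $T$ and to $W^{\circ}=W-h^{-1}(0)$, we obtain a smooth variety $\overline{W}$, proper over $\overline{Q}\times\PP^{1}$, in which $W^{\circ}$ is the complement of a simple normal crossings divisor $\bigcup_{i}E_{i}$. We put
\[
N_{i}=\ord_{E_{i}}h,\qquad E_{i}^{\circ}=E_{i}-\bigcup_{j\neq i}E_{j}.
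\]
If $N_{i}\ne0$, the leading term of $h$ is a function on the complement of the zero section in the normal bundle of $E_{i}^{\circ}$. The locus $\widetilde{E}_{i}$ where it equals $1$ is a $\mu_{|N_{i}|}$-torsor over $E_{i}^{\circ}$.

\begin{lem}\label{snc}
For $M\ne 0$ and $r\gg0$, we have
$\cl{C_{M,r}}=\sum_{i}[\widetilde{E}_{i}]$,
where $i$ runs through the indices such that $N_{i}\ne0$ and $M/N_{i}$ is a positive integer.
\end{lem}

\begin{proof}
We compute on $\overline{W}_{\cO}$ by Lemma \ref{anymodel}. The set $C_{M,r}$ is partitioned by the vector $(a_{i})$ of orders of contact with the $E_{i}$. This vector satisfies $\sum a_{i}N_{i}=M$, and the condition defining $B_{r}$ depends only on it. Only finitely many vectors occur. Indeed, $a_{i}$ is bounded in terms of $r$ if $E_{i}$ lies over $\overline{Q}-Q$. Every other component has $N_{i}\neq0$, and the zeros and poles of $h$ on $\overline{W}$ are disjoint.

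Fix such a vector and let $I$ be its support. Over the locus of points lying exactly on the $E_{i}$ with $i\in I$, consider the product of the normal bundles of these $E_{i}$ with their zero sections removed. Taking leading coefficients maps the $n$-jets with the given contact vector onto this $\Gm^{I}$-torsor, with affine spaces as fibers, for $n\gg0$. The condition on the leading coefficient of $h$ cuts out a torsor under the kernel of the character $(N_{i})_{i\in I}$ of $\Gm^{I}$.

If $I$ has at least two elements, the kernel contains $\Gm$, and the class is zero by Lemma \ref{basic} (ii). If $I=\{i\}$, then $a_{i}=M/N_{i}$ and the torsor is $\widetilde{E}_{i}$. All the vectors of the latter kind occur when $r\gg0$.
\end{proof}

\begin{lem}\label{leading}
For $m>0$ prime to $p$, we have $S_{m,r}(Y,\sigma)=\cl{C_{-m,r}}$.
\end{lem}

\begin{proof}
Put $u=t^{m}h$, and let $A_{n}\subset C_{-m,r}$ be the subset where $u\equiv1\bmod t^{n+1}$. Choose a smooth model of $W_{K}$ on which $C_{-m,r}$ is a cylinder. Replacing it by a smoothening of the closure of the graph of $u$, we may assume that $u$ is regular on it. By Lemma \ref{tube} (ii), we have $\cl{A_{n}}=S_{m,r}(Y,\sigma)$ for $n\gg0$.

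For $v=1+v_{1}t+\dots+v_{n}t^{n}$, the substitution $t\mapsto tv^{-1/m}$ acts on $\overline{W}(\cO)$. It preserves the centers of arcs and the orders of ideals. It maps $A_{n}$ bijectively onto the subset of $C_{-m,r}$ where $u\equiv v\bmod t^{n+1}$. For $\nu\gg n$, we thus obtain a bijective morphism $\A^{n}\times\pi_{\nu}A_{n}\to\pi_{\nu}C_{-m,r}$ over $X$. Hence $\cl{A_{n}}=\cl{C_{-m,r}}$.
\end{proof}

\begin{prop}\label{stable}
There are a class $S(Y,\sigma)\in K_{0}(X)$ and an integer $m_{0}$ prime to $p$ such that $S_{m,r}(Y,\sigma)=S(Y,\sigma)$ for every multiple $m$ of $m_{0}$ prime to $p$, every boundary datum, and $r\gg0$.
\end{prop}

\begin{proof}
Two boundary data can be pulled back to a common compactification of $Q$ without changing the sets $B_{r}$, and then one model $\overline{W}$ serves for both. By Lemmas \ref{snc} and \ref{leading}, for fixed $m$ the class $S_{m,r}$ with $r\gg0$ is therefore independent of $r$ and of the datum. Now fix $\overline{W}$, and let $m_{0}$ be the least common multiple of the $N_{i}'$ with $N_{i}<0$. For $m$ as in the statement, the class is the sum of the $[\widetilde{E}_{i}]$ with $N_{i}<0$ and $p\nmid N_{i}$.
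\end{proof}

\begin{prop}\label{Sprop}
\begin{enumerate}
\item Let $g\colon X\to X'$ be proper. The class $S(Y,\sigma)$ formed over $X'$ is the image by $Rg_{*}$ of the class formed over $X$.
\item Let $g\colon X'\to X$ be smooth, with $\dim Y\times_{X}X'\le d$. Then $S(Y\times_{X}X',\sigma)=g^{*}S(Y,\sigma)$.
\item Assume that $\Z/p\Z$ acts freely, and let $Z\subset Y$ be a smooth stable closed subscheme. Then $S(Y,\sigma)=S(Z,\sigma)+S(Y-Z,\sigma)$.
\item Assume that $\Z/p\Z$ acts freely and that $Y$ is finite over a locally closed subscheme $U\subset X$. Then $S(Y,\sigma)$ is a combination of sheaves supported on $\overline{U}-U$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) A boundary datum over $X$ is also one over $X'$.

(ii) Pull back a boundary datum and a smooth model $\cV$ of $Y_{m}$. The morphism $J_{n}(\cV\times_{X}X')\to J_{n}(\cV)\times_{X}X'$ has affine spaces as fibers. We conclude by Lemma \ref{basic} (i) and base change for $Ra_{!}$.

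(iii) Let $J$ be the ideal of the reduced closure of the image of $Z$ in $\overline{Q}$. Since $Y\to Q$ is \'etale, the ideal $J$ defines $Z_{m}$ in $Y_{m}$. Divide $Y_{m}(K)\cap B_{r}$ into the parts where $\ord J>n$ and $\ord J\le n$. For $n\gg r$, the first has class $S_{m,r}(Z,\sigma)$ by Lemma \ref{tube} (ii), applied to a smooth model mapping to $\overline{Q}$. The second has class $S_{m,(r,n)}(Y-Z,\sigma)$ for the datum $(I_{1},\dots,I_{s},J)$. Apply Proposition \ref{stable}.

(iv) The center of a point of $Y_{m}(K)\cap B_{r}$ lies in $\overline{U}$. If it lay in $U$, the image of the point would belong to $Q(\cO)$. The torsor $Y\to Q$ is trivial over $\cO$, whereas its pull-back by this point is $\Spec L_{m}$. This is a contradiction.
\end{proof}

\subsection{The fixed point formula}

We now take $X=\Spec k$, so that classes are numbers and $\overline{W}$ is proper over $k$.

\begin{lem}\label{rotation}
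For every $r$, we have
\[
\cl{C_{M,r}}=
\begin{cases}
\chi_{c}(Y)&\text{if }M>0,\\
\chi_{c}(W)&\text{if }M<0\text{ and }p\mid M.
\end{cases}
\]
\end{lem}

\begin{proof}
In both cases there is $c\in K$ with $c^{p}-c\in t^{M}(1+t\cO)$: we take $c=-t^{M}$ in the first case and $c=t^{M/p}$ in the second. The translation $w\mapsto w+c$ commutes with $\Z/p\Z$. It defines an automorphism of $W_{K}$ over $Q_{K}$ which adds $c^{p}-c$ to $h$. This automorphism maps $D_{M,r}$ onto $C_{M,r}$, so these sets have the same class.

Let $\overline{W}_{1}\to T$ be a smooth compactification of $W$ given by $\Res{d+1}$. By Lemma \ref{anymodel}, we have $\cl{D_{M,r}}=\chi_{c}(\pi_{n}D_{M,r})$ for $n\gg0$, with jets taken in $\overline{W}_{1}$. The group $\Gm$ acts on these jets by rescaling $t$, and it stabilizes $\pi_{n}D_{M,r}$. The fixed jets are the constant ones. The constant arcs in $D_{M,r}$ are the points of $h^{-1}(0)=Y$ if $M>0$, and all the points of $W$ if $M<0$. We conclude by Lemma \ref{basic} (iv).
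\end{proof}

\begin{lem}\label{residue}
We have $\sum_{i}N_{i}\,\chi_{c}(E_{i}^{\circ})=0$.
\end{lem}

\begin{proof}
We may assume that $\overline{W}$ is connected, of dimension $e+1$. The restriction to $E_{i}$ of $\Omega^{1}_{\overline{W}}(\log\bigcup_{j} E_{j})$ is an extension of $\cO_{E_{i}}$ by the logarithmic cotangent sheaf of $E_{i}$ with poles along $E_{i}-E_{i}^{\circ}$. Hence the degree of its $e$-th Chern class on $E_{i}$ is $(-1)^{e}\chi_{c}(E_{i}^{\circ})$. The divisor $\sum N_{i}E_{i}$ is principal, and the assertion follows.
\end{proof}

\begin{thm}[Fixed point formula]\label{fixed}
Assume $\Res{d+1}$. Then $L(\sigma,Y)=S(Y,\sigma)$.
\end{thm}

\begin{proof}
For $N\neq0$, put $\varepsilon_{N}=\sum_{N_{i}=N}\chi_{c}(E_{i}^{\circ})$. For every $M>0$, Lemmas \ref{basic} (iii), \ref{snc} and \ref{rotation} give
\[
\sum_{N>0,\ N\mid M}N'\varepsilon_{N}=\chi_{c}(Y).
\]
By induction on $M$, we obtain $\varepsilon_{1}=\chi_{c}(Y)$ and $\varepsilon_{N}=0$ for $N>1$.

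For $j\ge0$, let $c_{j}$ be the sum of the $N'\varepsilon_{N}$ over the negative integers $N$ with $\ord_{p}N=j$. Let $m$ be a multiple of all the $N_{i}'$ which is prime to $p$. By Lemma \ref{snc}, we have $\cl{C_{-p^{j}m,r}}=c_{0}+\dots+c_{j}$ for $r\gg0$. For $j=0$ this is $S(Y,\sigma)$, by Lemma \ref{leading}. For every $j\ge1$ it is $\chi_{c}(W)$, by Lemma \ref{rotation}. Therefore
\[
c_{0}=S(Y,\sigma),\qquad c_{1}=\chi_{c}(W)-c_{0},\qquad c_{j}=0\quad(j\ge2).
\]
Lemma \ref{residue} now reads $\chi_{c}(Y)=\sum_{j}p^{j}c_{j}=c_{0}+pc_{1}$. In other words,
\[
(p-1)S(Y,\sigma)=p\chi_{c}(W)-\chi_{c}(Y).
\]
On the other hand, $H^{*}_{c}(W,\Q_{\ell})$ is the invariant part of $H^{*}_{c}(Y\times\A^{1},\Q_{\ell})$, and translations act trivially on $H^{*}_{c}(\A^{1},\Q_{\ell})$. Hence $p\chi_{c}(W)=\chi_{c}(Y)+(p-1)L(\sigma,Y)$, and the theorem follows.
\end{proof}

\begin{cor}\label{proj}
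Theorem \ref{intro2} holds.
\end{cor}

\begin{proof}
With $s=w^{-1/m}$, the valuation ring of $L_{m}$ is $k[[s]]$ and the automorphism $w\mapsto w+1$ is $\rho_{m}$. Let $\cZ$ be the subscheme of equivariant points in the Weil restriction of $Y\otimes_{k}k[[s]]$ to $\cO$. Its generic fiber is $Y_{m}$, and $\cZ(\cO)=Y_{m}(K)$ since $Y$ is proper. The scheme in the statement is $J_{\nu-1}(\cZ)$. Apply Lemma \ref{tube} (i) and Theorem \ref{fixed}, with the datum $\overline{Q}=Q$.
\end{proof}

\begin{cor}\label{as}
Assume $\Res{d+1}$. Let $f$ be any function on a smooth variety $U$ of dimension $d$, and let $\cL_{\psi}(f)$ be its Artin--Schreier sheaf for a non-trivial character $\psi$ of $\mathbf{F}_{p}$. For $m$ sufficiently divisible and prime to $p$, and for $r\gg 0$, we have
\[
\chi_{c}(U,\cL_{\psi}(f))=\chi_{c}(U)-\cl{\{(\gamma,z)\in U(K)\times K\mid z^{p}-z=f(\gamma)-t^{-m},\ \ord I(\gamma)\le r\}},
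\]
where $I$ is the ideal of the boundary of a compactification of $U$.
\end{cor}

\begin{proof}
Let $Y\to U$ be the covering $z^{p}-z=f$. Then $Y_{m}$ is the hypersurface in the statement. We have $p\chi_{c}(U,\cL_{\psi}(f))=\chi_{c}(Y)-L(\sigma,Y)$ and $p\chi_{c}(U)=\chi_{c}(Y)+(p-1)L(\sigma,Y)$. Subtract and apply Theorem \ref{fixed}.
\end{proof}

\section{Riemann--Hurwitz formula}\label{s3}

From now on we assume $\Res{n+1}$, and $X$ is a variety of dimension $\le n$. In this section $U\subset X$ is a smooth connected locally closed subscheme.

\subsection{Finite \'etale coverings}

Let $V\to U$ be finite \'etale. For $\nu\ge0$, let $V^{(\nu)}$ be the fiber power of $V$ over $U$ indexed by $\Z/p^{\nu}\Z$, and let $\sigma$ be the cyclic shift. For $\nu\ge1$, let $P_{\nu}(V)\subset V^{(\nu)}$ be the open and closed subscheme where $\Z/p^{\nu}\Z$ acts freely. Let $Y_{\nu}(V)$ be the quotient of $P_{\nu}(V)$ by the group generated by $\sigma^{p}$. It is finite \'etale over $U$, and $\sigma$ induces a free action of $\Z/p\Z$ on it.

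\begin{defn}
We put $R(V)=\sum_{\nu\ge1}S(Y_{\nu}(V),\sigma)\in K_{0}(X)$.
\end{defn}

\begin{lem}\label{Radd}
The sum defining $R(V)$ is finite, and $R(V\sqcup V')=R(V)+R(V')$. If the pull-back of $V$ by every point of $U(K)\cap X(\cO)$ is tamely ramified, then $R(V)=0$.
\end{lem}

\begin{proof}
Consider a twisted arc of $Y_{\nu}(V)$ lying over $\gamma\in U(K)$. It gives a $K$-point of the quotient of $P_{\nu}(V)$ by $\Z/p^{\nu}\Z$. The fiber of $P_{\nu}(V)$ over this point is a $\Z/p^{\nu}\Z$-torsor with quotient $\Spec L_{m}$. It is therefore the spectrum of a cyclic field extension $K'/K$ of degree $p^{\nu}$.

The coordinates of the resulting $K'$-point of $V^{(\nu)}$ are the conjugates of a single point of $\gamma^{*}V$. Since the action is free, this point has residue field $K'$. Hence there is no twisted arc over $\gamma$ if $p^{\nu}>\deg V$ or if $\gamma^{*}V$ is tame. For the same reason, every twisted arc of $Y_{\nu}(V\sqcup V')$ lies in one of the open and closed subschemes $Y_{\nu}(V)$ and $Y_{\nu}(V')$.
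\end{proof}

\begin{prop}[Riemann--Hurwitz formula]\label{RH}
If $X$ is proper, then
\[
\chi_{c}(V)=\deg V\cdot\chi_{c}(U)-\chi(X,R(V)).
\]
\end{prop}

\begin{proof}
Write $V=(\widetilde{U}\times\Sigma)/\Gamma$ for a Galois covering $\widetilde{U}\to U$ with group $\Gamma$ and a finite $\Gamma$-set $\Sigma$. Put $a_{\nu}=L(\sigma,V^{(\nu)})$. The fixed points of $g\sigma$ on $\Sigma^{\Z/p^{\nu}\Z}$ correspond to those of $g^{p^{\nu}}$ on $\Sigma$. Hence
\[
a_{\nu}=\frac{1}{|\Gamma|}\sum_{g\in\Gamma}L(g,\widetilde{U})\cdot\#\Fix(g^{p^{\nu}},\Sigma).
\]
Only elements of $p$-power order contribute. Thus $a_{\nu}=\deg V\cdot\chi_{c}(U)$ for $\nu\gg0$, while $a_{0}=\chi_{c}(V)$.

The complement of $P_{\nu}(V)$ in $V^{(\nu)}$ consists of the tuples of period $p^{\nu-1}$, and is equivariantly isomorphic to $V^{(\nu-1)}$. Hence $a_{\nu}-a_{\nu-1}=L(\sigma,P_{\nu}(V))$. The number $L(\sigma,Y_{\nu}(V))$ is the average of the $L(\sigma^{1+pa},P_{\nu}(V))$, and these are all equal because every $\sigma^{1+pa}$ generates $\Z/p^{\nu}\Z$. By Theorem \ref{fixed} and Proposition \ref{Sprop} (i), we obtain
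\[
a_{\nu}-a_{\nu-1}=\chi(X,S(Y_{\nu}(V),\sigma)).
\]
Summing over $\nu$ gives the formula.
\end{proof}

\subsection{The virtual covering of a sheaf}

Let $B(U)$ be the Grothendieck group of finite \'etale coverings of $U$ under disjoint union, tensored with $\Q$. By Lemma \ref{Radd}, the map $R$ extends linearly to $B(U)$.

Let $\cF$ be a locally constant constructible sheaf on $U$. It corresponds to a representation $M$ of the group $\Gamma$ of a Galois covering $\widetilde{U}\to U$. For a subgroup $H\subset\Gamma$ and a character $\varphi\colon H\to\overline{\Lambda}^{\times}$, let $[M:\varphi]$ be the Jordan--H\"older multiplicity of $\varphi$ in the restriction of $M\otimes\overline{\Lambda}$ to $H$. We put
\[
\mu_{M}(H)=[M:1]-\frac{1}{p-1}\sum_{\varphi\text{ of order }p}[M:\varphi].
\]
By Burnside's theorem, there is a unique $\Q$-linear combination of finite $\Gamma$-sets whose number of $H$-fixed points is $\mu_{M}(H)$ for every $H$. It defines an element $b(\cF)\in B(U)$.

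The function $\mu_{M}$ is additive in $M$. It is compatible with pull-back by any homomorphism of finite groups, since only characters trivial on the kernel can occur. Hence $b(\cF)$ is independent of $\widetilde{U}$, is additive in short exact sequences, and commutes with arbitrary base change.

\begin{lem}\label{burnside}
We have $\deg b(\cF)=\rk\cF$ and $\chi_{c}(b(\cF))=\chi_{c}(U,\cF)$.
\end{lem}

\begin{proof}
The first equality is the case $H=1$. By \cite{Il}, we have
\[
\chi_{c}(U,\cF)=\frac{1}{|\Gamma|}\sum_{g}L(g,\widetilde{U})\Tr^{\mathrm{Br}}(g,M),
\]
where $g$ runs through the elements of $p$-power order and $\Tr^{\mathrm{Br}}$ is the Brauer trace. The number $L(g,\widetilde{U})$ depends only on the group $H$ generated by $g$. We may therefore replace the Brauer trace by its average over the generators of $H$.

For a character of $H$, this average is $1$, $-1/(p-1)$ or $0$ according as its order is $1$, $p$ or greater than $p$. For $M$ it is thus $\mu_{M}(H)$, the number of fixed points of $g$ on $b(\cF)$. The resulting sum is $\chi_{c}(b(\cF))$.
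\end{proof}

\section{The Swan function}\label{s4}

\subsection{Main theorem and its corollaries}\label{s41}

We keep the hypothesis $\Res{n+1}$. Let $\cF$ be a constructible sheaf on $X$. Choose a finite partition of $X$ into smooth connected locally closed subschemes $U$ on which $\cF$ is locally constant, and put
\begin{equation}\label{defirr}
\Irr(\cF)=\sum_{U}R\bigl(b(\cF|_{U})\bigr)\in K_{0}(X).
\end{equation}

\begin{thm}\label{main}
Assume $\Res{n+1}$, and let all varieties have dimension $\le n$. The formula \eqref{defirr} defines an endomorphism $\Irr$ of $K_{0}(X)$ with $\Irr^{n+1}=0$. For $\alpha\in K_{0}(X)$, put
\[
\Sw(\alpha)=\sum_{i\ge1}(-1)^{i-1}\rk\bigl(\Irr^{i}\alpha\bigr).
\]
This constructible function has the following properties.
\begin{enumerate}
\item If $X$ is proper, then $\chi(X,\alpha)=\int_{X}(\rk\alpha-\Sw(\alpha))\,d\chi$.
\item The formation of $\Sw$ commutes with smooth pull-back and with direct image by closed immersions. In particular, $\Sw(\cF)(x)$ depends only on the $k$-isomorphism class of the henselization of $(X,\cF)$ at $x$.
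\item Let $j\colon U\to X$ be an immersion and $\cF$ a locally constant sheaf on $U$ whose pull-back by every point of $U(K)\cap X(\cO)$ is tame. Then $\Irr(j_{!}\cF)=0$ and $\Sw(j_{!}\cF)=0$.
\item If $X$ is a smooth curve, then $\Sw(\cF)(x)$ is the Swan conductor $\sw_{x}\cF$.
\end{enumerate}
\end{thm}

We first derive two corollaries and give an example.

\begin{cor}\label{cutpaste}
Let $\cF$ and $\cF'$ be constructible sheaves on proper varieties $X$ and $X'$ of dimension $\le n$. Suppose given finite partitions $X=\bigsqcup Z_{i}$ and $X'=\bigsqcup Z_{i}'$ into locally closed subschemes, and isomorphisms $\phi_{i}\colon Z_{i}\to Z_{i}'$. Assume that, for every $i$ and every $x\in Z_{i}(k)$, the henselizations of $(X,\cF)$ at $x$ and of $(X',\cF')$ at $\phi_{i}(x)$ are $k$-isomorphic. Then $\chi(X,\cF)=\chi(X',\cF')$.
\end{cor}

\begin{proof}
By Theorem \ref{main} (ii), the two integrands in Theorem \ref{main} (i) correspond under the $\phi_{i}$.
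\end{proof}

No compatibility is required between the isomorphisms of germs, or between the normal bundles of the pieces.

For the next statement, assume that $\Lambda$ contains the $p$-th roots of unity. For $N\ge0$, let $\cL_{N}$ be the extension by zero to $\PP^{1}$ of the sheaf $\cL_{\psi}(u^{N})$ on $\A^{1}=\Spec k[u]$. The sheaf $\cL_{0}$ is constant on $\A^{1}$.

\begin{cor}\label{cc}
Let $\cF$ be a constructible sheaf on a smooth projective variety $X$ of pure dimension $\le n$. Let $f\colon X\to\PP^{1}$ be a morphism which has at most isolated characteristic points for $\cF$ along the fiber $X_{\infty}$. Let $X_{c}$ be a general closed fiber. For $N\gg0$ prime to $p$, we have
\begin{align*}
\sum_{x\in X_{\infty}}(CC(\cF),df)_{T^{*}X,x}
={}&\chi(X_{\infty},\cF)-(N+1)\chi(X_{c},\cF)\\
&+\int_{X_{\infty}}\bigl(\Sw(\cF\otimes f^{*}\cL_{N})-\Sw(\cF\otimes f^{*}\cL_{0})\bigr)\,d\chi .
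\end{align*}
\end{cor}

\begin{proof}
The sheaves $\cF\otimes f^{*}\cL_{N}$ and $\cF\otimes f^{*}\cL_{0}$ have the same ranks and are \'etale locally isomorphic outside $X_{\infty}$. By Theorem \ref{main} (i) and (ii), the integral equals $\chi(X,\cF\otimes f^{*}\cL_{0})-\chi(X,\cF\otimes f^{*}\cL_{N})$. Take $N$ greater than all the slopes of $Rf_{*}\cF$ at $\infty$. By the Grothendieck--Ogg--Shafarevich formula, this difference is $N\chi(X_{c},\cF)-\sw_{\infty}Rf_{*}\cF$.

The Milnor formula \cite[Theorem 5.9]{Sa} states that $(CC(\cF),df)_{T^{*}X,x}$ is minus the total dimension of the vanishing cycles at $x$. Hence the left hand side is $\chi(X_{\infty},\cF)-\chi(X_{c},\cF)-\sw_{\infty}Rf_{*}\cF$, and the formula follows.
\end{proof}

The two Euler characteristics on the right are themselves given by Theorem \ref{main} (i). The numbers on the left, for suitable pencils on blow-ups of $X$, determine all the multiplicities of $CC(\cF)$; see \cite{SY}. Thus the characteristic cycle is computed by twisted arcs, with no clean model.

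\begin{exa}
Let $X=\Spec k[x,y]$ and $U=\{x\neq0\}$. Let $\cF$ be the extension by zero of $\cL_{\psi}(y/x^{e})$, where $e\ge1$. Let $Y\to U$ be the corresponding covering. Then $b(\cF|_{U})=([Y]-[U])/(p-1)$.

The components of $P_{1}(Y)$ stable under the shift are copies of $Y$ on which it acts by $\sigma^{a}$, for $a\in\mathbf{F}_{p}^{\times}$. The other components carry no twisted arcs. Rescaling $t$ shows that $S(Y,\sigma^{a})=S(Y,\sigma)$. Hence $\Irr(\cF)=S(Y,\sigma)$.

The twist $Y_{m}$ is given by $y=x^{e}(z^{p}-z+t^{-m})$. If $x=ct^{a}+\cdots$ with $c\neq0$, then $y\in\cO$ if and only if $ea\ge m$ and $p\ord z\ge-ea$. Let $z_{0}$ be the coefficient of $t^{-ea/p}$ in $z$. The reduction of $y$ is $c^{e}$ if $ea=m$, is $c^{e}z_{0}^{p}$ if $p\mid ea$, and is $0$ otherwise. The last two cases contribute zero by Lemma \ref{basic} (ii).

If $p\nmid e$, then $\Irr(\cF)$ is therefore the class of the Kummer covering $y=c^{e}$ of $\{x=0,\ y\ne0\}$. In this case $\Sw(\cF)$ equals $e$ on this locus and $0$ elsewhere. If $p\mid e$, the ramification is fierce and $\Sw(\cF)=0$, although Kato's conductor along $x=0$ is $e$. In particular, $\Sw$ is not invariant under purely inseparable morphisms.
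\end{exa}

\subsection{Proof of the main theorem}\label{s42}

We first show that \eqref{defirr} is independent of the partition. Let $U$ be smooth and connected, and let $Z\subset U$ be a smooth closed subscheme. The formation of $Y_{\nu}(V)$ and of $b$ commutes with restriction. By Proposition \ref{Sprop} (iii), the term of $U$ in \eqref{defirr} is thus the sum of the terms of the connected components of $Z$ and of $U-Z$. Any two partitions have a common refinement whose members can be ordered so that each is closed in the complement of the preceding ones. Applying the preceding observation repeatedly gives the independence.

Since $b$ is additive, $\Irr$ is additive in short exact sequences and defines an endomorphism of $K_{0}(X)$. By Proposition \ref{Sprop} (iv), it maps a sheaf with support of dimension $e$ to a combination of sheaves with supports of dimension $<e$. Hence $\Irr^{n+1}=0$, and $\Sw(\alpha)$ is a constructible function.

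(i) By Proposition \ref{RH} and Lemma \ref{burnside}, for each member $U$ of the partition we have
\[
\chi_{c}(U,\cF)=\rk\cF|_{U}\cdot\chi_{c}(U)-\chi\bigl(X,R(b(\cF|_{U}))\bigr).
\]
Summing over $U$ and extending linearly, we obtain
\[
\chi(X,\alpha)=\int_{X}\rk\alpha\,d\chi-\chi(X,\Irr\alpha)
\]
for every $\alpha\in K_{0}(X)$. We apply this successively to $\alpha,\Irr\alpha,\dots,\Irr^{n}\alpha$. Since $\Irr^{n+1}=0$, the assertion follows.

(ii) The operator $\Irr$ commutes with smooth pull-back by Proposition \ref{Sprop} (ii), and with closed immersions by Proposition \ref{Sprop} (i). The same then holds for $\Sw$. An isomorphism between the henselizations of two pairs extends to a common \'etale neighborhood, which gives the last statement.

(iii) On each smooth connected stratum of $U$, the element $b(\cF)$ is a combination of quotients of the monodromy covering of $\cF$. These are tame along every point of $U(K)\cap X(\cO)$. Apply Lemma \ref{Radd}.

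(iv) Skyscraper sheaves have $\Sw=0$ by (iii). By additivity and (ii), the number $\Sw(\cF)(x)$ thus depends only on the representation defined by $\cF$ of the Galois group of the henselian local field at $x$. By the Katz--Gabber theorem \cite{Kat}, this representation is the monodromy at $0$ of a locally constant sheaf $\mathcal{G}$ on $\Gm$ which is tame at $\infty$. Let $j\colon\Gm\to\PP^{1}$ be the inclusion. By (ii) and (iii), the function $\Sw(j_{!}\mathcal{G})$ vanishes outside $0$. Then (i) and the Grothendieck--Ogg--Shafarevich formula give
\[
\Sw(j_{!}\mathcal{G})(0)=-\chi_{c}(\Gm,\mathcal{G})=\sw_{0}\mathcal{G}.
\]
This completes the proof. \qed

\end{document}
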